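\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\p}{\mathfrak p}
\newcommand{\Lf}{\mathsf L}
\newcommand{\Err}{\mathcal E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ph}{\operatorname{ph}}

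\title[A Spectral Refinement of the First Main Lemma]
{A Spectral Refinement of Langlands's First Main Lemma\\
for Local Epsilon Factors over Nonarchimedean Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11S37, 11S40, 14H70}
\keywords{local epsilon factors, cyclic extensions, Toda lattice,
$p$-adic integration, Lichtenbaum duality}

\begin{document}
\begin{abstract}
We show that Langlands's First Main Lemma for a cyclic extension of
degree $n$ is an average of a pointwise identity between functions of
$n+1$ variables. These functions are integrals over the isospectral
sets of the periodic Toda lattice and of its twisted form. We determine
exactly the characters for which they agree, and compute their common
value. For $n\ge4$ the identity is strictly stronger than the equality
of all character-twisted local factors.

The same argument refines the Second Main Lemma. It is uniform in the
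degree, the ramification, the conductors and the characteristic. As an
application we obtain a short local proof of the existence of local
epsilon factors.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a nonarchimedean local field and $\psi$ a nontrivial additive
character of $F$. Langlands's local construction of epsilon factors
\cite{Langlands} rests on identities between the local constants
$\Delta_E(\theta)$ of quasi-characters of finite separable extensions
$E/F$. Let $K/F$ be cyclic, let $S(K/F)$ be the character group of
$F^\times/\Nm K^\times$, and put $\chi_K=\chi\circ\Nm_{K/F}$. The First
Main Lemma states that
\begin{equation}\label{eq:FML}
 \Delta_K(\chi_K)\prod_{\mu\in S(K/F)}\Delta_F(\mu)
 =\prod_{\mu\in S(K/F)}\Delta_F(\mu\chi)
\end{equation}
for every quasi-character $\chi$ of $F^\times$. Ueda \cite{UedaFML}
gave a complete local proof in prime degree. We prove a finer identity,
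from which \eqref{eq:FML} follows by integration.

Throughout, a \emph{character} is unitary. A \emph{cyclic \'etale
algebra} $(K,\sigma)$ of degree $n\ge2$ is a Galois $F$-algebra with
group $\langle\sigma\rangle\simeq\Z/n$. Examples are a cyclic field
extension with a generator of its Galois group, and $F^n$ with the shift
$(\sigma x)_i=x_{i+1}$. For $c\in F^\times$, let $(K,\sigma,c)$ be the
central simple algebra generated by $K$ and $j$, with $jx=\sigma(x)j$
and $j^n=c$. Put $\mu_K(c)=\exp(2\pi i\operatorname{inv}(K,\sigma,c))$.

For $(r,a)\in K\times K^\times$ and an indeterminate $t$, put
\[
 M=\begin{pmatrix}t+r&a\\1&0\end{pmatrix},\qquad
 T=\sigma^{n-1}(M)\cdots\sigma(M)M,\qquad
 h_K(r,a)=(\operatorname{tr}T,\det T).
\]
Since $\sigma(T)=MTM^{-1}$, the pair $h_K(r,a)=(P,b)$ is defined over
$F$. Here
\[
 P=t^n+\Tr(r)t^{n-1}+\cdots,\qquad b=\Nm(-a).
\]
Let $\cB$ be the $(n+1)$-dimensional space of pairs $(P,b)$ with $P$
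monic of degree $n$ and $b\neq0$. Let $\cB^\circ$ be the dense open
subset on which the affine curve
\begin{equation}\label{eq:curve}
 z^2-P(t)z+b=0
\end{equation}
is smooth. Over $\cB^\circ$ the map $h_K$ is smooth and its fibres have
finite volume (Section~\ref{sec:toda}). For a character $\theta$ of
$K^\times$, define the \emph{spectral density}
\[
 \Phi_{K,\theta}(P,b)=\int_{h_K^{-1}(P,b)}\theta(a)\,
     \frac{dr\,d^\times a}{dP\,d^\times b}
 \qquad\bigl((P,b)\in\cB^\circ(F)\bigr).
\]
Additive measures are self-dual, $d^\times a=da/|\Nm a|$, and $dP$ is
the product measure on the coefficients. Let $v(P,b)$ be the volume of
$J(F)$, where $J$ is the Jacobian of \eqref{eq:curve}, for the invariant
form given by the differentials $t^k\,dt/(2z-P)$, $0\le k\le n-2$.

\begin{theorem}[Spectral First Main Lemma]\label{thm:main}
Let $K/F$ be a cyclic extension of any degree $n\ge2$. Let $\theta$ be a
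character of $K^\times$, and let $\chi_0,\dots,\chi_{n-1}$ be characters
of $F^\times$. Then
\begin{equation}\label{eq:main}
 \Phi_{K,\theta}=\Phi_{F^n,\;\chi_0\otimes\cdots\otimes\chi_{n-1}}
 \qquad\text{on }\cB^\circ(F)
\end{equation}
if and only if $\theta=\chi_0\circ\Nm_{K/F}$ and $\chi_i=\chi_0\mu^i$
for a generator $\mu$ of $S(K/F)$. The common value at $(P,b)$ is then
$\chi_0((-1)^nb)\,v(P,b)$ if $(P,b)\in h_K(K\times K^\times)$, and is
$0$ otherwise.
\end{theorem}

Theorem~\ref{thm:main} implies \eqref{eq:FML} in every degree
(Corollary~\ref{cor:FML}). The deduction uses only test functions of
three of the $n+1$ coordinates: $b$, $P(0)$, and the coefficient of
$t^{n-1}$. Moreover, local factors do not depend on the order of the
$\chi_i$, whereas \eqref{eq:main} holds for only $n\varphi(n)$ of the
$n!$ orderings of $\chi_0S(K/F)$. For $n\ge4$, therefore,
\eqref{eq:main} is strictly stronger than the equality of all
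character-twisted local factors.

The identity extends to two arbitrary cyclic \'etale algebras
$(K,\sigma)$ and $(K',\tau)$ of degree $n$. Put $L=K\otimes_FK'$, with
norms $\Nm_\tau:L\to K$ and $\Nm_\sigma:L\to K'$. Call characters
$\theta$ of $K^\times$ and $\theta'$ of $K'^\times$ a \emph{dual pair} if
\begin{equation}\label{eq:dual}
 \theta\circ\Nm_\tau=\theta'\circ\Nm_\sigma,\qquad
 \theta(\sigma x/x)=\mu_{K'}(\Nm x),\qquad
 \theta'(\tau y/y)=\mu_K(\Nm y)^{-1}
\end{equation}
for all $x\in K^\times$ and $y\in K'^\times$. The pairs in the Second
Main Lemma are of this form (see the proof of Lemma~\ref{lem:nilpotent}).

\begin{theorem}[Spectral duality]\label{thm:dual}
Let $(\theta,\theta')$ be a dual pair and let $(P,b)\in\cB^\circ(F)$.
If $(P,b)=h_K(r,a)=h_{K'}(r',a')$, then $\theta(a)=\theta'(a')$ and
\[
 \Phi_{K,\theta}(P,b)=\Phi_{K',\theta'}(P,b)=\theta(a)\,v(P,b).
\]
If $(P,b)$ does not lie in both images, then both densities vanish at
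$(P,b)$.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:dual} are the new statements of this
paper. They lead to a new local proof of the following known theorem.

\begin{theorem}[Langlands, Deligne]\label{thm:existence}
Let $\theta_i$ be quasi-characters of finite separable extensions
$E_i/F$. If $\sum n_i\Ind_{E_i/F}(\theta_i-1)=0$ as a virtual
representation of the Weil group of $F$, then
$\prod\Delta_{E_i}(\theta_i)^{n_i}=1$.
\end{theorem}

By Brauer induction, this says that $\Delta$ extends to a multiplicative
function of Weil representations which is inductive in dimension zero.

\subsection{Historical background}
The calculations behind \eqref{eq:FML} go back to Dwork \cite{Dwork}.
Deligne \cite{Deligne} proved Theorem~\ref{thm:existence} globally, and
Langlands's local manuscript remained unfinished. Its algebraic part is
treated in \cite[\S1]{Deligne} and by Koch and Zink \cite{KZ}. Ueda
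\cite{UedaFML,UedaSML} supplied the First and Second Main Lemmas through
a case-by-case comparison of Gauss sums. His proofs avoid local class
field theory; ours use it freely.

The linearization of the periodic Toda lattice is classical \cite{vMM},
as are the separated variables \cite{FM} in which we compute its volume
form. We include proofs valid in every characteristic. The idea of
comparing $p$-adic integrals fibre by fibre through Tate duality is due
to Groechenig, Wyss and Ziegler \cite{GWZ}, who applied it to Hitchin
systems. We add the twisted Toda lattice, the reciprocity law
$\theta(a)=\theta'(a')$, and the link with local constants. In
Section~\ref{sec:existence}, the use of highly ramified twists comes from
\cite{Deligne}, and the computation modulo $p$-power roots of unity is
close to that of Henniart \cite{Henniart}.

We do not obtain a spectral identity for non-Galois extensions, nor a
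converse to Theorem~\ref{thm:dual} when both algebras are fields.

\subsection{Structure of the proof}
Fix $(P,b)\in\cB^\circ(F)$. The fibre $X_K$ of $h_K$ is a dense open
subset of a $J$-torsor. There are only the following cases.
\begin{center}
\begin{tabular}{@{}p{0.30\textwidth}p{0.64\textwidth}@{}}
\toprule
Rational points & Argument\\
\midrule
Both fibres have one
& The volumes agree, and Weil reciprocity identifies the integrands
(Proposition~\ref{prop:reciprocity}).\\
\addlinespace
One fibre has none
& By duality, the integrand on the other fibre transforms by a nontrivial
character of $J(F)$ (Proposition~\ref{prop:vanishing}).\\
\bottomrule
\end{tabular}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
In the first case, Proposition~\ref{prop:reciprocity} shows that the two
integrands are constant and equal. Both fibres have volume $v(P,b)$ by
Corollary~\ref{cor:twisted}. In the second case, one integral is over the
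empty set, and the other vanishes by
Proposition~\ref{prop:vanishing}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the characters have the stated form. Then
$\theta(a)=\chi_0((-1)^nb)$ on $X_K(F)$, so the left side of
\eqref{eq:main} has the stated value. By
Proposition~\ref{prop:vanishing}(a), this value does not depend on the
generator $\sigma$. We may therefore assume $\mu=\mu_K$. Then $\theta$
and $\bigotimes_i\chi_0\mu^i$ satisfy \eqref{eq:dual}, with $K'=F^n$ and
$\mu_{K'}=1$, and Theorem~\ref{thm:dual} applies.

Conversely, assume \eqref{eq:main}. Proposition~\ref{prop:constants}
gives an equality of Euler factors
$\Lf(\theta\chi_K|\cdot|^s)=\prod_i\Lf(\chi_i\chi|\cdot|^s)$ for every
$\chi$. At $s=0$, the left side has a simple pole if $\theta\chi_K=1$ and
none otherwise. The right side has a pole of order
$\#\{i:\chi_i\chi=1\}$. Hence $\theta=\chi_0\circ\Nm$, and the
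$\chi_i/\chi_0$ enumerate $S(K/F)$. Choose $(P,b)\in\cB^\circ(F)$ in the
image of $h_K$. There $|\Phi_{K,\theta}|=v(P,b)$, which is the whole
volume of $X_{F^n}(F)$. The locally constant unimodular function
$\prod\chi_i(a_i)$ is therefore constant on that fibre. By
Proposition~\ref{prop:rigidity}, $\mu=\chi_{i+1}/\chi_i$ does not depend
on $i$, and so it generates $S(K/F)$.
\end{proof}

\subsection{Equal and mixed characteristic}
In Theorems~\ref{thm:main} and~\ref{thm:dual}, the characteristic affects
only the reference for Theorem~\ref{thm:LS}. The residue characteristic
$p$ plays no role before Section~\ref{sec:existence}.

\subsection{Organization of the paper}
Section~\ref{sec:constants} collects facts about local constants and
cyclic algebras. Section~\ref{sec:toda} describes the fibres of $h_K$, and
Section~\ref{sec:reciprocity} compares them. Section~\ref{sec:recover}
recovers local factors from spectral densities and proves the rigidity
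statement used above. Section~\ref{sec:existence} proves
Theorem~\ref{thm:existence}.

\section{Local constants and cyclic algebras}\label{sec:constants}

\subsection{Local constants and Lamprecht's formula}
For a finite separable extension $E/F$, write $\cO_E$, $\p_E$, $k_E$,
$q_E$, $v_E$, $\varpi_E$ and $U_E^m$ for the integers, maximal ideal,
residue field, its order, the valuation, a uniformizer and the unit
groups. Put $\psi_E=\psi\circ\Tr_{E/F}$, and let $\p_E^{-o_E}$ be the
largest ideal on which it is trivial. If $\theta$ has conductor
$m=m(\theta)$ and $v_E(\gamma)=m+o_E$, then
\[
 \Delta_E(\theta)=\Delta_E(\theta,\psi_E)=\theta(\gamma)\,
 \ph\Bigl(\sum_{u\in U_E^0/U_E^m}\psi_E(u/\gamma)\theta(u)^{-1}\Bigr),
 \qquad\ph(w)=w/|w|.
\]
The sum has absolute value $q_E^{m/2}$. One has $\Delta_E(1)=1$,
$\Delta_E(\theta)\Delta_E(\theta^{-1})=\theta(-1)$, and
\begin{equation}\label{eq:elementary}
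 \Delta_E(\theta,\psi_E(c\,\cdot))=\theta(c)\Delta_E(\theta),\qquad
 \Delta_E(\theta\nu)=\nu(\varpi_E)^{m+o_E}\Delta_E(\theta)
 \quad(\nu\text{ unramified}).
\end{equation}

Call $\theta$ \emph{tame} if $m\le1$ and \emph{wild} otherwise. For wild
$\theta$, a \emph{stationary element} is a $c\in E^\times$ with
$\theta(1+x)=\psi_E(cx)$ for $v_E(x)>(m-1)/2$. Its class modulo $U_E^1$
depends only on $\theta|U_E^{m-1}$. Lamprecht's formula and the stable
twist formula \cite[Theorem~4.5 and Proposition~4.7]{UedaFML} read
\begin{equation}\label{eq:Lamprecht}
 \Delta_E(\theta)=\theta(c)^{-1}\psi_E(c)\,g_\theta,\qquad
 \Delta_E(\theta\nu)=\nu(c)^{-1}\Delta_E(\theta)
 \quad(m(\nu)\le m/2).
\end{equation}
Here $g_\theta=1$ for even $m$. For $m=2d+1$ and $v_E(e)=d$, one has
$g_\theta=\ph\sum_{x\in k_E}H_\theta(x)$, where
\begin{equation}\label{eq:critical}
 H_\theta(x)=\psi_E(cex)\theta(1+ex)^{-1},\qquad
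 H_\theta(x+y)=H_\theta(x)H_\theta(y)\psi_E(ce^2xy).
\end{equation}
If $E'/E$ is tame, then $\theta\circ\Nm_{E'/E}$ has conductor
$e(E'/E)(m-1)+1$, and $c$ is stationary for it. Indeed,
$\Tr\cO_{E'}=\cO_E$, and $\Nm(1+x)\equiv1+\Tr x\pmod{\p_E^m}$ for
$x\in E'$ with $v_E(x)>(m-1)/2$.

\subsection{Dirichlet integrals}
For a finite \'etale $F$-algebra $B$, define $\Delta_B$ and the Euler
factor $\Lf$ as products over the factors of $B$. On $B$, write $|\cdot|$
for $|\Nm(\cdot)|$. Tate's local functional equation
\cite[(3.2.1)]{Tate} is
\begin{equation}\label{eq:Tate}
 \int_B\widehat f\,\Theta\,d^\times x=\Gamma_B(\Theta)\int_Bf\,\Theta^{-1}dx,
 \qquad
 \Gamma_B(\Theta)=\frac{\Theta(-1)}{\Delta_B(\Theta|\cdot|^{-1/2})}\,
   \frac{\Lf(\Theta)}{\Lf(\Theta^{-1}|\cdot|)}.
\end{equation}
Both integrals converge absolutely if $f$ is a Schwartz--Bruhat function
and $|\Theta|=|\cdot|^s$ with $0<s<1$.

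\begin{lemma}[Dirichlet integral]\label{lem:Dirichlet}
Let $|\Theta|=|\cdot|^s$ with $0<s<1/N$, where $N=\dim_FB$. For a
Schwartz--Bruhat function $\phi$ on $F$,
\[
 \int_B\widehat\phi(\Tr x)\Theta(x)\,d^\times x
 =\Gamma_B(\Theta)\int_F\phi(y)\Theta(y)^{-1}dy,
\]
and both integrals converge absolutely.
\end{lemma}

\begin{proof}
Put $\Lambda_k=\varpi_F^k\cO_B$. Let $f_k$ be the convolution of the
measure $\phi(y)\,dy$ on $F\subset B$ with the uniform probability
density on $\Lambda_k$. Then $\widehat f_k$ is $\widehat\phi\circ\Tr$
times the indicator function of the dual lattice of $\Lambda_k$. Apply
\eqref{eq:Tate} to $f_k$. For $y\in F^\times$, the mean of
$|\Theta|^{-1}$ over $y+\Lambda_k$ is $|y|_F^{-Ns}$ if
$y\notin\Lambda_k$, and is a fixed multiple of
$|\varpi_F^k|_F^{-Ns}\le|y|_F^{-Ns}$ otherwise. By dominated convergence,
the right sides tend to the stated limit. Taking $\Theta=|\cdot|^s$ and
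$\widehat\phi$ the indicator function of a ball gives absolute
convergence on the left. Now let $k\to\infty$.
\end{proof}

\subsection{Cyclic algebras}
We use the following facts from \cite[Chapters~XIII--XIV]{Serre}. The map
$\mu_K$ is a character with kernel $\Nm K^\times$, and $\mu_K^n=1$. For a
finite extension $F'/F$, the character of $K\otimes F'$ is
$\mu_K\circ\Nm_{F'/F}$. If $K$ is a field, $\mu_K$ runs through the
generators of $S(K/F)$ as $\sigma$ varies. Hilbert's Theorem~90 holds for
every cyclic \'etale algebra. In the group ring we put
\begin{equation}\label{eq:derivative}
 \partial_\sigma=\sum_{k=1}^{n-1}k\sigma^k,\qquad\text{so that}\qquad
 (\sigma-1)\partial_\sigma=n-\Nm_\sigma.
\end{equation}

\section{Isospectral sets of the periodic Toda lattice}\label{sec:toda}

\subsection{The spectral curve}
A singular point of \eqref{eq:curve} satisfies $P'(t)=0$ and
$P(t)^2=4b$, so $\cB^\circ$ is dense in every characteristic. Fix
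$(P,b)\in\cB^\circ(F)$. Let $C^\circ$ be the curve \eqref{eq:curve}, and
let $\iota$ be its involution $z\mapsto P-z$. The curve is geometrically
irreducible, since two polynomial roots $z$ with product $b$ would be
constant. Over $t=\infty$, the equation for $z/t^n$ has the simple roots
$1$ and $0$. Thus $C^\circ$ has a smooth completion
$C=C^\circ\cup\{\infty_+,\infty_-\}$. The function $t$ has simple poles at
the rational points $\infty_\pm$, and
\[
 \dv z=n(\infty_--\infty_+),\qquad
 (z/t^n)(\infty_+)=1,\qquad(zt^n)(\infty_-)=b.
\]
The form $dt/(2z-P)$ has no zero or pole on $C^\circ$, and vanishes to
order $n-2$ at $\infty_\pm$. Hence $C$ has genus $g=n-1$, and the forms
$t^k\,dt/(2z-P)$, $0\le k<g$, are a basis of its regular differentials.
Let $\omega$ be the corresponding translation-invariant top form on $J$
and on its torsors. Put $\delta=[\infty_+-\infty_-]\in J(F)$.

\subsection{The split lattice}
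First let $K=F^n$, with coordinates $(r_i,a_i)_{i\in\Z/n}$. Let $X$ be the
scheme-theoretic fibre over $(P,b)$. Put
$M_i=\left(\begin{smallmatrix}t+r_i&a_i\\1&0\end{smallmatrix}\right)$, and
define monic polynomials $Q_{i,k}$ of degree $k$ by
\begin{equation}\label{eq:continuant}
 Q_{i,-1}=0,\qquad Q_{i,0}=1,\qquad
 Q_{i,k+1}=(t+r_{i+k})Q_{i,k}+a_{i+k}Q_{i,k-1}.
\end{equation}
With $A_i=Q_{i,n}$, $U_i=Q_{i,n-1}$ and $V_i=a_iQ_{i+1,n-2}$, one has
\[
 M_{i+n-1}\cdots M_i=\begin{pmatrix}A_i&a_iU_{i+1}\\U_i&V_i\end{pmatrix},
 \qquad A_{i+1}\equiv V_i\pmod{U_{i+1}}.
\]
At a point of $X$ this matrix has trace $P$ and determinant $b$. Thus
$(z-A_i)(z-V_i)=a_iU_iU_{i+1}$ on $C$. Let $D_i\subset C^\circ$ be the
effective divisor of degree $g$ defined by $U_i=0$, $z=A_i$, and put
\[
 f_i=\frac{z-V_i}{U_i}=\frac{a_iU_{i+1}}{z-A_i}.
\]
For a function $f$ and a divisor $D=\sum n_yy$ disjoint from $\dv f$, write
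$f(D)=\prod\Nm(f(y))^{n_y}$, with norms taken to the ground field.

\begin{lemma}[Floquet functions]\label{lem:Floquet}
One has
\begin{equation}\label{eq:Floquet}
 \dv f_i=D_{i+1}-D_i+\infty_--\infty_+,\qquad
 (f_i/t)(\infty_+)=1,\qquad(tf_i)(\infty_-)=-a_i.
\end{equation}
Moreover $\prod_if_i=z$ and $z(D_i)=\prod_{k=1}^{n-1}a_{i+k}^k$.
\end{lemma}

\begin{proof}
On $C^\circ$, the zero scheme of $z-V_i$ is given by $U_iU_{i+1}=0$,
$z=V_i$. It is therefore $\iota D_i+D_{i+1}$, while the zero divisor of
$U_i$ is $D_i+\iota D_i$. The two expressions for $f_i$ give its leading
terms at $\infty_+$ and $\infty_-$. This proves \eqref{eq:Floquet}, which
implies $\prod f_i=z$.

Let $R_k$ be the product of the values of $Q_{i,k+1}$ at the roots of
$Q_{i,k}$. By \eqref{eq:continuant} and the symmetry of the resultant,
$R_k=a_{i+k}^k(-1)^{k(k-1)}R_{k-1}$. Since $R_0=1$ and $z(D_i)=R_{n-1}$,
the last formula follows.
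\end{proof}

\begin{proposition}[Linearization]\label{prop:linearization}
The map $(r,a)\mapsto[D_0]$ identifies $X$ with a dense open subscheme of
$\Pic^g(C)$, and the shift with translation by $\delta$. The map $h_{F^n}$
is smooth over $\cB^\circ$, and there
\begin{equation}\label{eq:volume}
 \Omega:=\bigwedge_i(dr_i\wedge\dlog a_i)
 =\pm\,\omega\wedge dP\wedge\dlog b.
\end{equation}
\end{proposition}

Here $dQ$, for a monic polynomial $Q$, is the wedge product of the
differentials of its lower coefficients.

\begin{proof}
Write $A=A_0$, $U=U_0$ and $Q_k=Q_{0,k}$.

\smallskip\noindent\emph{Step 1: the open immersion.}
Let $Y$ be the open subscheme of the scheme of effective divisors of
degree $g$ consisting of those that lie in $C^\circ$ and are embedded in
the affine line by $t$. Over any $F$-algebra, its points correspond to the
pairs $(A,U)$ of monic polynomials of degrees $n,n-1$ such that
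\begin{equation}\label{eq:Mumford}
 \deg(P-A)\le n-2,\qquad A(P-A)\equiv b\pmod U;
\end{equation}
the divisor is $U=0$, $z=A$. No nonzero regular differential vanishes on
such a divisor, because $U$ divides no nonzero polynomial of degree less
than $g$. Thus $h^0=1$ on $Y$, and $Y\to\Pic^g(C)$ is an open immersion.

The Euclidean algorithm recovers $r_0,\dots,r_{n-1}$ and
$a_1,\dots,a_{n-1}$ from $(A,U)$. Hence $(r,a)\mapsto(A,U,b)$ is an open
immersion, with image the locus where the remainders have degrees
$n-2,\dots,0$. There $V_0$ is the unique polynomial of degree at most
$n-2$ with $AV_0\equiv b\pmod U$. The equation $A+V_0=P$ is thus
equivalent to \eqref{eq:Mumford}, and $X$ is open in $Y$. The fibres are
smooth of the expected dimension $n-1$, so $h_{F^n}$ is smooth along them.
The assertion about the shift follows from \eqref{eq:Floquet}.

\smallskip\noindent\emph{Step 2: $X$ is not empty.}
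Over $\overline F$, choose a class $\mathcal L$ such that each
$\mathcal L+i\delta$ is represented by a divisor $D_i\in Y$. Define $f_i$
and $a_i$ by \eqref{eq:Floquet}. The poles of $f_{i+1}-t-a_i/f_i$ are
bounded by $D_{i+1}$, so this function is a constant $r_i$. Then
$M_i\binom{f_i}1=f_i\binom{f_{i+1}}1$, and $T$ has the eigenvalue
$\prod f_i=z$. Its determinant is $\prod(-a_i)=(zt^n)(\infty_-)=b$, so its
trace is $z+b/z=P$. Since $\Pic^g(C)$ is irreducible, $X$ is dense.

\smallskip\noindent\emph{Step 3: the volume form.}
For $1\le k<n$, equation~\eqref{eq:continuant} gives
\[
 dQ_{k+1}\wedge dQ_k
 =\pm a_k^k\,dr_k\wedge\dlog a_k\wedge dQ_k\wedge dQ_{k-1}.
\]
Hence $\Omega=\pm\,dA\wedge dU\wedge\dlog b/z(D_0)$. It suffices to prove
\eqref{eq:volume} on the \'etale cover of a dense open set over which $U$
has distinct roots $t_1,\dots,t_g$. Let $\mathcal V$ be their Vandermonde
determinant, put $z_j=A(t_j)$, and let $c$ be the common coefficient of
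$t^{n-1}$ in $A$ and $P$. Then $z(D_0)=\prod z_j$,
$dU=\pm\mathcal V\bigwedge dt_j$ and $P(t_j)=z_j+b/z_j$. Modulo $db$ and
the $dt_j$,
\[
 \mathcal V\,dA=\pm\,dc\wedge\bigwedge_jdz_j,\qquad
 \mathcal V\,dP=\pm\,dc\wedge\bigwedge_j(2z_j-P(t_j))\dlog z_j.
\]
Consequently
\[
 \Omega=\pm\,\mathcal V\bigwedge_j\frac{dt_j}{2z_j-P(t_j)}
        \wedge dP\wedge\dlog b.
\]
The form preceding $dP$ is the pullback of $\omega$ to $C^g$.
\end{proof}

\subsection{The twisted lattice}
Now let $(K,\sigma)$ be arbitrary, and put $K(C)=K\otimes F(C)$. Let
$\overline X_K$ be the $J$-torsor obtained by twisting $\Pic^g(C)$ by $K$
through translation by $\delta$. Thus
\[
 \overline X_K(F)=\{\mathcal L\in\Pic^g(C)(K):
      \sigma\mathcal L=\mathcal L+\delta\}.
\]

\begin{corollary}[Twisted fibres]\label{cor:twisted}
The fibre $X_K$ is dense and open in $\overline X_K$, and
$\Phi_{K,\theta}(P,b)=\int_{X_K(F)}\theta(a)|\omega|$. If
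$\overline X_K(F)\ne\emptyset$, then $X_K(F)$ has volume $v(P,b)$. A point
$(r,a)\in X_K(F)$ determines $f\in K(C)^\times$ and a divisor $D$ on
$C^\circ_K$, representing the point, with
\begin{equation}\label{eq:twisted}
\begin{gathered}
 \dv f=\sigma D-D+\infty_--\infty_+,\qquad
 (f/t)(\infty_+)=1,\qquad(tf)(\infty_-)=-a,\\
 \Nm_\sigma f=z,\qquad z(D)=\partial_\sigma a.
\end{gathered}
\end{equation}
\end{corollary}

\begin{proof}
The map $(r,a)\mapsto(\sigma^ir,\sigma^ia)_i$ identifies
$K\times K^\times$ with the $K$-points of the split lattice on which
$\sigma$ acts as the shift. The same holds after tensoring with any
$F$-algebra. So $h_K$ is the twist of $h_{F^n}$ by the shift. The form
$\Omega$ is shift-invariant and descends. Its measure is
$dr\,d^\times a$, because in any basis the self-dual measure on $K$ is
$|\mathrm{disc}|^{1/2}$ times the coordinate measure. Now apply
Lemma~\ref{lem:Floquet} and Proposition~\ref{prop:linearization}, with
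$f=f_0$ and $D=D_0$. A torsor with a rational point is isomorphic to $J$,
and proper closed subvarieties have measure zero.
\end{proof}

In particular, the preimage of $\cB^\circ$ is a nonempty Zariski open set,
and it has full measure in $K\times K^\times$.

\section{Reciprocity and duality on the spectral curve}\label{sec:reciprocity}

\subsection{Two nonempty fibres}
In the next lemma and its proof, $L^\times$ and its subgroups are written
additively.

\begin{lemma}[Crossed-product identity]\label{lem:crossed}
Let $a,x\in K^\times$, $a',y\in K'^\times$ and $\alpha,\beta,w\in L^\times$
satisfy
\begin{gather}
 \Nm_\tau\alpha=\partial_\sigma a,\qquad
 \Nm_\sigma\beta=\partial_\tau a',\qquad
 a-a'=(\sigma-1)\alpha-(\tau-1)\beta,\label{eq:alphabeta}\\
 a=\Nm_\tau w+(\sigma-1)x,\qquad a'=\Nm_\sigma w+(\tau-1)y.\label{eq:wxy}
\end{gather}
Then $\mu_{K'}(\Nm x)\,\mu_K(\Nm y)=1$.
\end{lemma}

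\begin{proof}
Put $u=\partial_\sigma w+x-\alpha$ and $u'=\partial_\tau w+y-\beta$. By
\eqref{eq:derivative},
\[
 \Nm_\tau u=\partial_\sigma\bigl(a-(\sigma-1)x\bigr)+nx-\partial_\sigma a
 =\Nm x,
\]
and likewise $\Nm_\sigma u'=\Nm y$. Moreover
\begin{align*}
 (\sigma-1)u&=(n-\Nm_\sigma-\Nm_\tau)w+a-(\sigma-1)\alpha,\\
 (\tau-1)u'&=(n-\Nm_\sigma-\Nm_\tau)w+a'-(\tau-1)\beta.
\end{align*}
These agree by \eqref{eq:alphabeta}. Hence the $F$-linear maps
$j:\lambda\mapsto u'\cdot\sigma(\lambda)$ and
$j':\lambda\mapsto u\cdot\tau(\lambda)$ of $L$ commute, where the dot is
multiplication in $L$. Their $n$th powers are the scalars $\Nm y$ and
$\Nm x$. Also $j$ commutes with $K'$, and $j'$ with $K$. Thus $L$ is a
module of dimension $n^2$ over the central simple algebra
$(K,\sigma,\Nm y)\otimes(K',\tau,\Nm x)$ of dimension $n^4$. This algebra
is therefore split, and the two invariants add up to zero.
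\end{proof}

\begin{proposition}[Isospectral reciprocity]\label{prop:reciprocity}
Let $(\theta,\theta')$ be a dual pair. If $(r,a)\in X_K(F)$ and
$(r',a')\in X_{K'}(F)$, then $\theta(a)=\theta'(a')$.
\end{proposition}

\begin{proof}
Let $(f,D)$ and $(f',D')$ be given by \eqref{eq:twisted}. The conjugates
of $D$ avoid those of $D'$ on a nonempty Zariski open subset of the smooth
irreducible variety $X_K\times X_{K'}$. Since $\theta(a)$ and
$\theta'(a')$ are locally constant, we may assume that our pair lies in
this subset. Put $\alpha=f'(D)$ and $\beta=f(D')$ in $L^\times$. By
\eqref{eq:twisted}, $\Nm_\tau\alpha=z(D)=\partial_\sigma a$ and
$\Nm_\sigma\beta=z(D')=\partial_\tau a'$.

Apply Weil reciprocity, over each factor of $L$, to the tame symbols
$(-1)^{v(f)v(f')}f^{v(f')}/f'^{\,v(f)}$. The symbol is $-1$ at $\infty_+$
and $-a/a'$ at $\infty_-$. The points of $C^\circ$ contribute
$f(\tau D'-D')/f'(\sigma D-D)$. Hence
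\[
 \frac a{a'}\cdot\frac{\tau\beta/\beta}{\sigma\alpha/\alpha}=1,
\]
which completes \eqref{eq:alphabeta}.

Next we solve \eqref{eq:wxy}. Since $\tau$ permutes the factors of $K'$
transitively, we can write $a'=a'_0\cdot\tau y/y$, where $a'_0$ equals $1$
outside a single factor. Since $\Nm a'_0=(-1)^nb=\Nm a$, we have
$\mu_K(\Nm a'_0)=1$. Thus $a'_0=\Nm_\sigma w$ for some $w\in L^\times$. The
element $a/\Nm_\tau w$ has norm $1$, so it equals $\sigma x/x$ for some
$x\in K^\times$. Now \eqref{eq:dual} and Lemma~\ref{lem:crossed} give
\[
 \theta(a)/\theta'(a')=\mu_{K'}(\Nm x)\,\mu_K(\Nm y)=1.\qedhere
\]
\end{proof}

\subsection{An empty fibre}
We use the following part of the duality theorem of Lichtenbaum
\cite{Lichtenbaum}, extended to positive characteristic by Saito
\cite{Saito}; see also \cite[\S1]{KRS}.

\begin{theorem}[Lichtenbaum, Saito]\label{thm:LS}
Let $C$ be a smooth projective geometrically connected curve over $F$.
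Taking invariants at closed points defines a pairing
$\Br(C)\times\Pic(C)\to\mathbf Q/\Z$ with trivial left kernel.
\end{theorem}

\begin{proposition}[Solvability and vanishing]\label{prop:vanishing}
Let $(P,b)\in\cB^\circ(F)$.
\begin{enumerate}[label=(\alph*)]
\item $X_K(F)\ne\emptyset$ if and only if $z(Z)\in\Nm K^\times$ for every
divisor $Z$ of degree zero supported on $C^\circ$.
\item Suppose that $\theta(\sigma x/x)=\mu_{K'}(\Nm x)^{\pm1}$ for all $x$,
with a fixed sign. If $X_{K'}(F)=\emptyset$, then
$\Phi_{K,\theta}(P,b)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $Z$, and suppose $X_K(F)\neq\emptyset$. For almost every
$(r,a)\in X_K(F)$, the translate by $[Z]\in J(F)$ is a point
$(\tilde r,\tilde a)$ of $X_K(F)$. Write $\tilde D-D-Z=\dv w$, with
$w\in K(C)^\times$ and $w(\infty_+)=1$. Put $x=w(\infty_-)\in K^\times$. By
\eqref{eq:twisted}, $\tilde f=f\cdot\sigma w/w$, so
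$\tilde a=a\cdot\sigma x/x$. Weil reciprocity, \eqref{eq:twisted} and
\eqref{eq:derivative} give
\[
 x^n=w(\dv z)=z(\dv w)=\frac{\partial_\sigma(\tilde a/a)}{z(Z)}
    =\frac{x^n}{\Nm(x)\,z(Z)}.
\]
Thus
\begin{equation}\label{eq:translation}
 \tilde a=a\cdot\sigma x/x,\qquad\Nm x=z(Z)^{-1}.
\end{equation}
This proves the necessity in (a).

For the sufficiency, let $\mathcal A$ be the class of $(K(C),\sigma,z)$.
It lies in $\Br(C)$, since $z$ is a unit on $C^\circ$ and $zt^{\mp n}$ is a
unit at $\infty_\pm$. By hypothesis and the moving lemma, it pairs
trivially with all classes of degree zero. It vanishes at $\infty_+$,
because $(z/t^n)(\infty_+)=1$. Hence $\mathcal A=0$ by
Theorem~\ref{thm:LS}, and $z=\Nm_\sigma f$ for some $f\in K(C)^\times$. The
divisor $\dv f-\infty_-+\infty_+$ is killed by $\Nm_\sigma$. The divisors
on $C_K$ form a permutation module, so this divisor has the form
$\sigma D-D$. Then $D$ has the same degree on each component of $C_K$.
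Adding a multiple of $\infty_+$ makes this degree $g$, and gives a point
$[D]\in\overline X_K(F)$. Apply Corollary~\ref{cor:twisted}.

For (b), we may assume $X_K(F)\ne\emptyset$. Part (a) for $K'$ gives a $Z$
with $\mu_{K'}(z(Z))\ne1$. Translation by $[Z]$ preserves $|\omega|$. By
\eqref{eq:translation}, it multiplies $\theta(a)$ by
$\mu_{K'}(z(Z))^{\mp1}$ almost everywhere. The integral therefore vanishes.
\end{proof}

\section{From spectral densities to local constants}\label{sec:recover}

\subsection{Integration over the base}

\begin{proposition}[Recovery of local factors]\label{prop:constants}
Let $K,K'$ be cyclic \'etale algebras of degree $n$, with characters
$\theta,\theta'$ such that $\Phi_{K,\theta}=\Phi_{K',\theta'}$. Then
$\Lf(\theta\chi_K)=\Lf(\theta'\chi_{K'})$ for every quasi-character $\chi$
of $F^\times$, and $\Delta_K(\theta\chi_K)/\Delta_{K'}(\theta'\chi_{K'})$
does not depend on $\chi$.
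\end{proposition}

\begin{proof}
\emph{Step 1: a change of variables.}
For $x,y\in K^\times$, make the classical Miura substitution
\[
 r=\sigma x+y,\qquad a=-xy,
\]
and put $u_1=\Nm x$, $u_2=\Nm y$. At $t=0$ one has
$M\binom x1=x\binom{\sigma x}1$. Thus $\binom x1$ is an eigenvector of
$T(0)$ with eigenvalue $u_1$. Hence $b=u_1u_2$ and $P(0)=u_1+u_2$. In split
coordinates, $dr_i\equiv x_{i+1}\dlog x_{i+1}-y_i\dlog x_i$ modulo the
$da_j$. Taking the determinant gives
\[
 dr\,d^\times a=|u_1-u_2|\,d^\times x\,d^\times y.
\]

Conversely, suppose that the off-diagonal entries of $T(0)$ are units,
which excludes a null set of $(r,a)$. Let $u_1\in F$ be a simple root of
$z^2-P(0)z+b$. There is a unique eigenvector $\binom x1$ for $u_1$, and $x$
is a unit. Since $\sigma(T)=MTM^{-1}$, uniqueness gives
$M\binom x1=x\binom{\sigma x}1$ at $t=0$. Thus $(r,a,u_1)$ comes from
exactly one pair $(x,y)$, with $y=-a/x$. It follows that
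\begin{equation}\label{eq:Miura}
 \iint\theta(-xy)\,G(\Nm x,\Nm y,P)\,d^\times x\,d^\times y
 =\int_{\cB^\circ(F)}\Phi_{K,\theta}(P,b)
   \sum_{(u_1,u_2)}\frac{G(u_1,u_2,P)}{|u_1-u_2|}\,dP\,d^\times b
\end{equation}
whenever the left side converges absolutely. The sum is over the ordered
pairs of distinct roots in $F$ of $z^2-P(0)z+b$.

\smallskip\noindent\emph{Step 2: gamma factors.}
Fix $0<s_0<1/2n$. Let $\chi,\chi'$ have absolute value $|\cdot|^{s_0}$, and
let $\phi$ be the indicator function of a small ball around $1$ in $F$.
Take $G=\chi(u_1)\chi'(u_2)\widehat\phi(c)$, where $c=\Tr x+\Tr y$ is the
coefficient of $t^{n-1}$ in $P$. The right side of \eqref{eq:Miura} is the
same for $K$ and $K'$. Lemma~\ref{lem:Dirichlet}, for $K\times K$ and
$K'\times K'$, therefore gives
\[
 R(\chi)R(\chi')=\theta(-1)\theta'(-1),\qquad\text{where}\quad
 R(\chi)=\Gamma_K(\theta\chi_K)/\Gamma_{K'}(\theta'\chi_{K'}).
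\]
So $R$ is constant on the quasi-characters of absolute value
$|\cdot|^{s_0}$. For unitary $\chi$, the function $R(\chi|\cdot|^s)$ is
rational in $q_F^{-s}$, and hence equals this constant identically.

By \eqref{eq:Tate}, this function is a monomial times two quotients of
Euler factors. The zeros and poles of one quotient lie on
$\operatorname{Re}s=0$, and those of the other on $\operatorname{Re}s=1$.
Hence neither has any. They tend to $1$ as $\operatorname{Re}s\to+\infty$
and $\operatorname{Re}s\to-\infty$, respectively, so both equal $1$. Both
assertions now follow from \eqref{eq:Tate}.
\end{proof}

\begin{corollary}[First Main Lemma]\label{cor:FML}
Identity \eqref{eq:FML} holds for every cyclic extension $K/F$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:constants} to \eqref{eq:main} with $\chi_0=1$.
The quotient $\Delta_K(\chi_K)/\prod_i\Delta_F(\mu^i\chi)$ equals its value
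at $\chi=1$.
\end{proof}

\subsection{Rigidity of the ordering}

\begin{proposition}[Constant integrands]\label{prop:rigidity}
If $\prod_i\chi_i(a_i)$ is constant on the split fibre $X(F)$ over one
point of $\cB^\circ(F)$, then $\chi_{i-1}\chi_{i+1}=\chi_i^2$ for all
$i\in\Z/n$.
\end{proposition}

\begin{proof}
The class $\delta$ has exact order $n$. Indeed, suppose that a function
$\phi=\phi_0(t)+\phi_1(t)z$ has divisor $k(\infty_--\infty_+)$, with
$0<k<n$. Then $\phi-\iota\phi=\phi_1\cdot(2z-P)$ has poles of order less
than $n$. Thus $\phi_1=0$ and $\phi=\iota\phi$, which is impossible.

Let $W_0\subset\Pic^g(C)$ be the theta divisor formed by the classes of
effective divisors containing $\infty_+$, and put $W_i=W_0-i\delta$. These
$n$ irreducible divisors are distinct, because the theta polarization is
principal. The divisor $W_1$ is formed by the classes of effective divisors
containing $\infty_-$. Hence the rational function $z(D_0)$ on $\Pic^g(C)$
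has divisor $n(W_1-W_0)$, and $z(D_i)$ has divisor $n(W_{i+1}-W_i)$.
Lemma~\ref{lem:Floquet} gives $a_i^n=(-1)^nb\,z(D_{i+1})/z(D_i)$, so
\[
 \dv a_i=W_{i+2}-2W_{i+1}+W_i.
\]
Since $C(F)$ is Zariski dense in $C$, the divisor $W_{i+1}$ has a smooth
rational point lying on no other $W_j$. Let $\epsilon$ be a local equation
there. Near this point, $\prod_j\chi_j(a_j)$ is a constant multiple of
$(\chi_{i-1}\chi_i^{-2}\chi_{i+1})(\epsilon)$. The function $\epsilon$
takes all small values, and $X(F)$ is dense in $\Pic^g(C)(F)$. This
character is therefore trivial.
\end{proof}

\section{The local construction of epsilon factors}\label{sec:existence}

\subsection{Relations and the error term}
Let $R_+(F)$ be the free abelian group on the isomorphism classes
$[E,\theta]$, with $E/F$ finite separable and $\theta$ of finite order.
Tensor product of algebras makes it a ring. A \emph{relation} is an element
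$\rho=\sum n_i[E_i,\theta_i]$ with $\sum n_i\Ind_{E_i/F}\theta_i=0$. It is
a relation \emph{for} $G=\Gal(L/F)$ if the $\theta_i$ are characters of
subgroups of $G$. Put
\[
 \Err(\rho,\chi)=\prod_i\Delta_{E_i}(\theta_i\chi_{E_i})^{n_i},
\]
and call $\rho$ \emph{balanced} if this does not depend on the
quasi-character $\chi$. We show that all relations are balanced.

By \eqref{eq:elementary}, this property does not depend on $\psi$. For each
base field we may thus assume that $\psi$ is trivial on $\p_F$ and induces
a nontrivial character of $k_F$ invariant under $x\mapsto x^p$. This
normalization persists in tame extensions. By \eqref{eq:elementary} and the
induction formula for Artin conductors \cite[Chapter~VI, \S2]{Serre},
$\Err(\rho,\chi)$ is unchanged by unramified twists of $\chi$. It therefore
suffices to test $\chi$ of finite order. Balanced relations remain balanced
after twisting and after induction to a subfield. Note that
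$[E,\theta]\rho$ is induced from a twist of the base change $\rho_E$.

\begin{theorem}[Generators {\cite[\S1]{Deligne}, \cite[\S2]{KZ}}]
\label{thm:generators}
The relations for the solvable group $G$ are generated by inductions of
twists of the following relations for subquotients of $G$. In each case the
base field is again called $F$.
\begin{enumerate}[label=(\Roman*)]
\item $[K,1]-\sum_{\mu\in S(K/F)}[F,\mu]$, with $K/F$ cyclic of prime degree.
\item $[K,\theta]-[K',\theta']$, where $K\ne K'$ are cyclic of the same
prime degree, $\theta$ and $\theta'$ have the same pullback to $KK'$, and
$\theta$ is not Galois invariant.
\item $[K,1]-\sum_{\eta\in\widehat A/H}[F_\eta,\eta']$. Here
$\Gal(L/F)=A\rtimes H$, the group $H\ne1$ acts faithfully and irreducibly on
the elementary abelian group $A$, and $K=L^H$. The field $F_\eta$ is the
fixed field of $A\rtimes H_\eta$, where $H_\eta$ is the stabilizer of
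$\eta$, and $\eta'$ is the extension of $\eta$ trivial on $H_\eta$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Nilpotent groups]\label{lem:nilpotent}
Relations of types \textup{(I)} and \textup{(II)} are balanced. Hence so is
every relation for a nilpotent group.
\end{lemma}

\begin{proof}
Type (I) is Corollary~\ref{cor:FML}. For type (II) it suffices to verify
\eqref{eq:dual}, by Theorem~\ref{thm:dual} and
Proposition~\ref{prop:constants}. The character
$x\mapsto\theta(\sigma x/x)$ is nontrivial, and is trivial on
$\Nm_\tau L^\times$, where $L=KK'$. It therefore equals $\mu_{K'}\circ\Nm$
for a suitable generator $\tau$. Let $y\in K'^\times$. Since $\tau y/y$ has
norm $1$, we can write $\tau y/y=\Nm_\sigma w$, and then
$\Nm_\tau w=\sigma x/x$. Apply Lemma~\ref{lem:crossed} to $w^{-1}$, with
$a=a'=\alpha=\beta=1$. It gives
\[
 \theta'(\tau y/y)=\theta(\sigma x/x)=\mu_{K'}(\Nm x)=\mu_K(\Nm y)^{-1}.
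\]
Type (III) does not occur for nilpotent groups.
\end{proof}

In type (III), put $E=L^A$. The group $A$ is its own centralizer and is the
unique minimal normal subgroup. If wild inertia is nontrivial, then $A$ lies
in its centre, so wild inertia equals $A$. Otherwise inertia is cyclic and
nontrivial, so it equals $A$. We treat the latter case first.

\subsection{Tame relations}

\begin{lemma}[Tame extensions]\label{lem:tame}
Every relation for the Galois group of a tame extension is balanced.
\end{lemma}

\begin{proof}
We may assume that $\rho$ has type (III). Then $A$ has prime order
$\ell\ne p$, the extension $K/F$ is totally ramified of degree $\ell$, and
$E/F$ is unramified. Its degree $f>1$ is the order of $q=q_F$ modulo $\ell$.
There are $k=(\ell-1)/f$ orbits of characters $\eta\ne1$, each with
$F_\eta=E$. By Lemma~\ref{lem:nilpotent}, both $[E,1]\rho$ and
$([E,1]-\sum_{\nu\in S(E/F)}[F,\nu])\rho$ are balanced. The $\nu$ are
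unramified, so $\Err(\rho,\chi)^f=\Err(\rho,1)^f$. Since $\ell\nmid f$, it
suffices to prove $\Err(\rho,\chi)\equiv1$ modulo a prime above $\ell$, for
$\chi=1$ and for ramified $\chi$ of finite order. All the local constants
are units at this prime. Euler's criterion gives
$\epsilon:=(-1)^kq^{(\ell-1)/2}\equiv1$.

Since $\eta\equiv1$, we have $\Delta_E(\eta)\equiv-q^{-f/2}$. Hence
$\Err(\rho,1)\equiv\epsilon$.

Let $\chi$ have conductor $m\ge1$. Then so do $\chi^\ell$ and $\chi_E\eta$,
because $\ell\nmid q(q-1)$. One has
$\Delta_K(\chi_K)=\Delta_F(\chi^\ell,\psi^\ell)$. For $m=1$ the two Gauss
sums are identical. For $m>1$, use \eqref{eq:Lamprecht} and
\eqref{eq:critical} with the same $c,e\in F$ on both sides. Raising a sum to
the $\ell$th power is additive modulo $\ell$, so
\[
 \Delta_K(\chi_K)\equiv q^{m(\ell-1)/2}\Delta_F(\chi)^\ell.
\]
By \eqref{eq:FML} and \eqref{eq:elementary},
$\Delta_E(\chi_E\eta)\equiv\Delta_E(\chi_E)=(-1)^{m(f-1)}\Delta_F(\chi)^f$.
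Since $kf$ is even, $\Err(\rho,\chi)\equiv\epsilon^m\equiv1$.
\end{proof}

\begin{lemma}[Tame twists and Sylow descent]\label{lem:descent}
Let $\rho$ be a relation for $G$, and let $F'$ be the fixed field of a Sylow
$p$-subgroup of $G$.
\begin{enumerate}[label=(\alph*)]
\item $\Err(\rho,\chi\nu)=\Err(\rho,\chi)$ for every $\chi$ and every tame $\nu$.
\item $\Err(\rho,\chi)^{[F':F]}$ does not depend on $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The extension $F'/F$ is tame, and $\rho_{F'}$ is balanced by
Lemma~\ref{lem:nilpotent}.

For (a), twist $\rho$ and enlarge $G$, so that $\chi=1$. If $\theta_i$ is
wild, let $c_i$ be a stationary element. If $\theta_i$ is tame, let $E_i^0$
be the maximal tame subextension of $E_i/F$, and write
$\theta_i=\theta_i^0\circ\Nm_{E_i/E_i^0}$ with $\theta_i^0$ tame. In this
case choose $c_i\in E_i$ with
\begin{equation}\label{eq:traceone}
 \Tr_{E_i/E_i^0}(c_i)=1,\qquad
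 v_F\bigl(\Tr_{E_i/E_i^0}(c_ix)\bigr)\ge v_F(x)\quad(x\in E_i);
\end{equation}
any element of trace $1$ and maximal valuation will do. Then
$\psi_{E_i}(c_i\,\cdot)$ and $\psi_{E_i^0}$ induce the same character of the
common residue field, on which the norm is a power of Frobenius. Thus
\eqref{eq:elementary} gives
\[
 \Delta_{E_i}(\theta_i\nu_{E_i})
 =(\theta_i\nu_{E_i})(c_i)^{-1}\Delta_{E_i^0}(\theta_i^0\nu_{E_i^0}).
\]
Taking invariants under wild inertia shows that
$\sum_{\theta_i\text{ tame}}n_i[E_i^0,\theta_i^0]$ is a relation. It is
balanced by Lemma~\ref{lem:tame}. Together with \eqref{eq:Lamprecht}, this
gives
\[
 \Err(\rho,\nu)=\nu(c_\rho)^{-1}\Err(\rho,1),\qquad
 c_\rho=\prod_i\Nm_{E_i/F}(c_i)^{n_i}.
\]
The same $c_i$ may be used after base change to $F'$. For stationary
elements this was noted in Section~\ref{sec:constants}. For
\eqref{eq:traceone}, use a basis of a tame extension of $E_i^0$ formed from
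a residue basis and powers of a uniformizer. Such a basis remains orthogonal
for the valuation over the totally wildly ramified extension $E_i$. So the
last formula holds for $\rho_{F'}$ with the same $c_\rho$. Since $\rho_{F'}$
is balanced, $c_\rho\in U_{F'}^1\cap F=U_F^1$. This proves (a).

For (b), an irreducible tame representation is induced from a tame character
of an unramified extension. There is thus a tame relation
$[F',1]-\sum_j[F_j,\nu_j]$ with each $F_j/F$ unramified. Its product with
$\rho$ is balanced by Lemma~\ref{lem:tame}, and $[F',1]\rho$ is balanced.
Write $\sim$ for equality up to a factor independent of $\chi$. Using (a)
over $F_j$, then Lemma~\ref{lem:tame}, then (a) over $F$, we obtain
\[
 1\sim\prod_j\Err([F_j,\nu_j]\rho,\chi)=\prod_j\Err([F_j,1]\rho,\chi)
 \sim\prod_j\prod_{\nu\in S(F_j/F)}\Err(\rho,\chi\nu)
 =\Err(\rho,\chi)^{[F':F]}.\qedhere
\]
\end{proof}

\subsection{Wild relations}

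\begin{proposition}[Constancy of the error term]\label{prop:balanced}
Every relation is balanced.
\end{proposition}

\begin{proof}
We may assume that $\rho$ has type (III) and that $A$ is wild inertia. Then
$E/F$ is tame, and $K/F$ is totally ramified of degree $d=|A|$, a power of
$p$. By Lemma~\ref{lem:descent}(a), we need only compare $\chi=1$ with wild
$\chi$ of $p$-power order. By Lemma~\ref{lem:descent}(b), it suffices to show
that $\Err(\rho,\chi)$ is a root of unity of $p$-power order in both cases.

\smallskip\noindent\emph{Step 1: stationary elements.}
Put $B=\prod_{\widehat A/H}F_\eta$. Its homomorphisms to $E$ are indexed by
$\widehat A$. The ramification subgroups of $A$ are $H$-stable, so all
nontrivial $\eta$ have the same conductor $m\ge2$ as characters of
$E^\times$. Let $\xi\in B$ be $0$ on the factor $F$, and stationary for
$\eta'$ on each other factor. Its conjugate $\xi_\eta\in E$ is stationary for
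$\eta\neq1$, and $\xi_\eta-\xi_{\tilde\eta}$ is stationary for
$\eta/\tilde\eta$ when $\eta\ne\tilde\eta$. Hence $\xi$ generates $B$, and
its characteristic polynomial $\Pi$ satisfies
\[
 \Pi'(\xi)\equiv u:=\prod_{\eta\ne1}\xi_\eta\in F^\times
\]
modulo principal units.

Let $\chi$ be wild, with stationary element $c$. For $\eta\ne1$, the
restriction of $\eta$ to $U_E^{m-1}$ determines $\eta$, so it is not
$H$-invariant. It therefore cannot cancel the restriction of $\chi_E$. Thus
every $\chi_{F_\eta}\eta'$ is wild, and $c+\xi$ represents their stationary
elements modulo principal units. Since $\Ind\chi_K$ then has no invariants
under wild inertia, $\chi_K$ is wild too. Let $c_K$ be stationary for it.
Lemma~\ref{lem:descent}(a) and \eqref{eq:Lamprecht} give
\begin{equation}\label{eq:norms}
 \Nm_{K/F}(c_K)\equiv\Nm_{B/F}(c+\xi)\pmod{U_F^1}.
\end{equation}

For wild $\theta$ of $p$-power order, \eqref{eq:Lamprecht} shows that
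$\Delta(\theta)/g_\theta$ has $p$-power order. It remains to treat the
factors $g_\theta$.

\smallskip\noindent\emph{Step 2: $p=2$.}
By \eqref{eq:critical}, $H_\theta^2$ is an additive character. Hence
$\overline{H_\theta(x)}=H_\theta(x+x_0)/H_\theta(x_0)$ for some $x_0$.
Summing over $x$ gives $g_\theta^2=H_\theta(x_0)$, so $g_\theta^8=1$.

\smallskip\noindent\emph{Step 3: $p$ odd.}
Now $H_\theta(x)$ is $\psi_E(ce^2x^2/2)$ times an additive character, in the
notation of \eqref{eq:critical}. Up to a $p$th root of unity, $g_\theta$ is
therefore the Weil index of $x\mapsto\psi_E(cx^2/2)$. This also holds in even
conductor, where both are $1$. The Weil index is multiplicative, and equals
$1$ on hyperbolic forms \cite{Weil}. For wild $\chi$, it thus suffices to show
that the $d$-dimensional forms
\[
 \Tr_{K/F}(c_Kx^2)\qquad\text{and}\qquad\Tr_{B/F}((c+\xi)x^2)
\]
are isometric. The determinant of $\rho$ is trivial and the $\eta'$ have odd
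order, so $K$ and $B$ have the same discriminant modulo squares. By
\eqref{eq:norms}, so do the two forms. It remains to find in each a totally
isotropic subspace of dimension $(d-1)/2$.

Principal units are squares, so the second form is isometric to
$\Tr(u(c+\xi)x^2/\Pi'(\xi))$. Euler's formula gives $\Tr(\xi^j/\Pi'(\xi))=0$
for $0\le j\le d-2$. The polynomials in $\xi$ of degree at most $(d-3)/2$
therefore form the required subspace. For the first form, let $\Pi_K$ be the
minimal polynomial of $\varpi_K$. Since $K^\times=F^\times K^{\times2}$, the
form is isometric to a multiple of $\Tr(x^2/\Pi_K'(\varpi_K))$, and the same
argument applies.

For $\chi=1$, only the factors $\Delta(\eta')$ with $\eta\ne1$ contribute.
The argument with $c=0$ gives a totally isotropic subspace of dimension
$(d-1)/2$ for $\Tr(\xi x^2)$ on $\prod_{\eta\ne1}F_\eta$. This form has
dimension $d-1$, so it is hyperbolic.
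\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Every quasi-character is a character of finite order times the pullback of
some $|\cdot|_F^s$. Group the terms of
$\sum n_i([E_i,\theta_i]-[E_i,1])$ by the class of $|\cdot|_F^s$ modulo
characters of finite order. Representations induced from different classes
have no common constituent. Each group is therefore an unramified twist of a
relation. By Proposition~\ref{prop:balanced},
\begin{equation}\label{eq:final}
 \prod_i\Delta_{E_i}(\theta_i)^{n_i}
 =\prod_i\left(\frac{\Delta_{E_i}(\theta_i\chi_{E_i})}
                    {\Delta_{E_i}(\chi_{E_i})}\right)^{n_i}
\end{equation}
for every $\chi$.

Let $\chi$ have large conductor $m$ and stationary element $c$. Let $E$ be
one of the $E_i$, with ramification index $e$. For $x\in E$ with
$v_E(x)\ge em/2$, one has $\Nm(1+x)\equiv1+\Tr x\pmod{\p_F^m}$, so
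$\chi_E(1+x)=\psi_E(cx)$. Thus $\chi_E$ has conductor $em+O(1)$, and its
stationary elements $c'$ satisfy $v_E(c'/c-1)\ge em/2-O(1)$. By
\eqref{eq:Lamprecht}, the right side of \eqref{eq:final} is
$\prod\theta_i(c)^{-n_i}$ for large $m$. This product is $1$, since
$\det\Ind_{E_i/F}(\theta_i-1)=\theta_i|_{F^\times}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Deligne}
P.~Deligne, \emph{Les constantes des \'equations fonctionnelles des
fonctions $L$}, Modular Functions of One Variable II, Lecture Notes in Math.
\textbf{349}, Springer, 1973, 501--597.

\bibitem{Dwork}
B.~M.~Dwork, \emph{On the Root Number in the Functional Equation of the
Artin--Weil $L$-Series}, Ph.D. thesis, Columbia University, 1954.

\bibitem{FM}
H.~Flaschka and D.~W.~McLaughlin, \emph{Canonically conjugate variables for
the Korteweg--de Vries equation and the Toda lattice with periodic boundary
conditions}, Progr. Theoret. Phys. \textbf{55} (1976), 438--456.

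\bibitem{GWZ}
M.~Groechenig, D.~Wyss and P.~Ziegler, \emph{Mirror symmetry for moduli spaces
of Higgs bundles via $p$-adic integration}, Invent. Math. \textbf{221} (2020),
505--596.

\bibitem{Henniart}
G.~Henniart, \emph{Galois $\varepsilon$-factors modulo roots of unity},
Invent. Math. \textbf{78} (1984), 117--126.

\bibitem{KZ}
H.~Koch and E.-W.~Zink, \emph{Extendible functions and local root numbers:
remarks on a paper of R.~P.~Langlands}, arXiv:2112.14739.

\bibitem{KRS}
A.~Krishna, J.~Rathore and S.~Sadhukhan, \emph{Duality for cohomology of split
tori on curves over local fields}, arXiv:2302.06069.

\bibitem{Langlands}
R.~P.~Langlands, \emph{On the Functional Equation of the Artin $L$-functions},
Yale University preprint, 1970.

\bibitem{Lichtenbaum}
S.~Lichtenbaum, \emph{Duality theorems for curves over $p$-adic fields},
Invent. Math. \textbf{7} (1969), 120--136.

\bibitem{vMM}
P.~van Moerbeke and D.~Mumford, \emph{The spectrum of difference operators and
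algebraic curves}, Acta Math. \textbf{143} (1979), 93--154.

\bibitem{Saito}
S.~Saito, \emph{Arithmetic on two dimensional local rings}, Invent. Math.
\textbf{85} (1986), 379--414.

\bibitem{Serre}
J.-P.~Serre, \emph{Local Fields}, Graduate Texts in Mathematics \textbf{67},
Springer, 1979.

\bibitem{Tate}
J.~Tate, \emph{Number theoretic background}, Proc. Sympos. Pure Math.
\textbf{33}, Part~2, Amer. Math. Soc., 1979, 3--26.

\bibitem{UedaFML}
F.~Ueda, \emph{A Local Proof of Langlands's First Main Lemma for Local Epsilon
Factors over Nonarchimedean Local Fields}, 2026, arXiv:2610.10583.

\bibitem{UedaSML}
F.~Ueda, \emph{A Local Proof of Langlands's Second Main Lemma for Local Epsilon
Factors over Nonarchimedean Local Fields}, 2026, arXiv:2609.13960.

\bibitem{Weil}
A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math.
\textbf{111} (1964), 143--211.
\end{thebibliography}
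\end{document}
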